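\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\arcsinh}{arcsinh}
\newcommand{\II}{\mathrm{II}}

\begin{document}
\title{Scalar Curvature and the Rigidity of Spherical Caps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a family of semilinear equations on a compact $3$--manifold with boundary, we prove a level set inequality adapted to the scalar curvature bound $R\geq 6$. As the main application, we show that the analogue of Min-Oo's conjecture is true for small caps in $S^3$, with no restriction on the topology and no assumption that the metric be close to the round one: if $R\geq 6$, and the boundary has the metric and at least the mean curvature of a cap of radius $\leq\pi/9$, then the manifold is that cap. We also show that, in dimension three, the perturbative rigidity theorem of Brendle and Marques holds for every cap smaller than a hemisphere. This range is sharp.
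\end{abstract}

\maketitle

\section{Introduction}

Let $D$ be a compact smooth domain in the unit sphere $(S^3,\bar g)$, and let $H_0$ be the mean curvature of $\partial D$, with the sign that is positive for small balls. Call a compact, connected, oriented $3$--manifold $(\Omega,g)$ a \emph{competitor} for $D$ if its boundary is identified isometrically with $\partial D$, and its scalar curvature $R$ and boundary mean curvature $H$ satisfy
\begin{equation}\label{comp}
R\geq 6,\qquad H\geq H_0.
\end{equation}
We say that $D$ is \emph{rigid} if every competitor is isometric to $D$.

The corresponding rigidity of Euclidean balls, under the condition $R\geq 0$, is a local form of the positive mass theorem \cite{Miao,ST}. Min-Oo conjectured that the hemisphere is rigid as well, but Brendle, Marques and Neves \cite{BMN} found counterexamples. This left open whether any spherical cap is rigid, that is, whether the local positive mass theorem survives on some definite scale when the cosmological constant is positive. In this note we show that it does, in dimension three.

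Our method comes from Stern \cite{Stern}, who applied the Gauss equation and the Gauss--Bonnet theorem to all level sets of a harmonic map in order to remove the Ricci term from the Bochner identity. To make this argument sharp on the sphere, we change the equation. Given a smooth even function $m:\mathbb R\to\mathbb R$, consider positive solutions of
\begin{equation}\label{pde}
\Delta u=u\Big(m(\eta)+\frac{\eta}{2}\,m'(\eta)\Big),\qquad \eta:=\frac{|\nabla u|}{u}.
\end{equation}
Where $\nabla u\neq0$, let $H_\Sigma$ and $\mathring A$ be the mean curvature and trace-free second fundamental form of the level sets $\Sigma_t=u^{-1}\{t\}$ with respect to $\nu=\nabla u/|\nabla u|$, and put
\begin{align*}
Q&:=\big|\nabla^{\Sigma}\log|\nabla u|\big|^2+\tfrac12|\mathring A|^2+\tfrac34\big(H_\Sigma-m'(\eta)\big)^2,\\
G&:=3+m-\eta m'+\frac{mm'}{\eta}-\frac{(m')^2}{4}.
\end{align*}
Along $\partial\Omega$, with outward unit normal $n$, write $f=u|_{\partial\Omega}$, $a=|\nabla f|$ and $z=\partial_nu$. Set $\omega:=\langle\nabla f,\nabla\arcsinh(z/a)\rangle$ where $a>0$, and $\omega:=0$ where $a=0$. All of our results rest on the following inequality, in which the integrands on the right are taken to be zero where $\nabla u=0$.

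\begin{theorem}\label{key}
Let $u$ be a smooth positive solution of \eqref{pde} on a compact, oriented $3$--manifold $(\Omega,g)$. Suppose that $u$ has no critical points, or that $\chi(\Sigma_t)$ is essentially bounded above. Then
\begin{equation}\label{main}
2\pi\int\chi(\Sigma_t)\,dt\geq\int_\Omega|\nabla u|\Big(Q+G+\frac{R-6}{2}\Big)+\int_{\partial\Omega}\Big(H|\nabla u|-\omega-\frac{m(\eta)}{\eta}z\Big),
\end{equation}
with equality if $u$ has no critical points.
\end{theorem}

The proof is given in Section \ref{derive}. The case $m=0$ is Stern's inequality, with boundary terms as in \cite{BS,AKY}. For $m=\eta^2$ the function $1/u$ is harmonic, and one recovers the monotonicity formula of Agostiniani, Mazzieri and Oronzio \cite{AMO}; see also \cite{MW}. The choice suited to the sphere is
$$m(\eta)=\eta^2-1.$$
Then $G\equiv0$, and \eqref{pde} becomes the linear equation $\Delta w=w$ for $w=1/u$. If $d$ is the distance from a point of $S^3$, then $u=\sin d$ is a solution with $Q\equiv 0$.

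The main application is the rigidity of small convex domains.

\begin{theorem}\label{global}
Let $D\subset S^3$ be a smooth convex domain which lies in a closed geodesic ball of radius $\pi/9$, and whose boundary has principal curvatures at least $\cot(\pi/9)$. Then $D$ is rigid. In particular, every geodesic ball of radius $\delta\leq\pi/9$ is rigid.
\end{theorem}

\begin{corollary}\label{closed}
Let $(M^3,g)$ be closed, connected and oriented, with $R\geq6$. If an open subset of $M$ is isometric to the complement in $S^3$ of a closed ball of radius less than $\pi/9$, then $M$ is the unit sphere.
\end{corollary}

\begin{remark}
Some restriction on the size is needed. Among the examples of \cite{BMN} are metrics that are round near the equator, so caps of radius close to $\pi/2$ are not rigid. We do not determine the largest radius of a rigid cap, and we do not expect it to be $\pi/9$.
\end{remark}

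The closest earlier result is due to Brendle and Marques \cite{BM}. They proved that a cap in $S^n$ of radius $\delta$, with $\cos\delta\geq2/\sqrt{n+3}$, is rigid among metrics that are sufficiently $C^2$--close to the round one. Cox, Miao and Tam \cite{CMT} enlarged this radius, though not to $\pi/2$. The non-perturbative theorems known to us require a further hypothesis: for instance, that the metric be conformal to the round one \cite{HW1}, that $\Ric\geq n-1$ \cite{HW2}, that $\Ric>0$ and the boundary be isoperimetric in the double \cite{Eich}, or that $g\geq\bar g$ \cite{Lott}. To our knowledge, no cap was previously known to be rigid under \eqref{comp} alone. Level set methods with a positive cosmological constant have also been developed by Agostiniani, Borghini and Mazzieri \cite{ABM}, who use them to define mass-type invariants of compact manifolds with minimal boundary.

To prove Theorem \ref{global}, we solve \eqref{pde} on a competitor with the boundary values of $\sin d$, and minimize the boundary integrand in \eqref{main} over the unknown normal derivative. This strategy is modeled on the quasi-local masses of Wang--Yau \cite{WY} and Alaee--Khuri--Yau \cite{AKY}. The use of a semilinear equation goes back to \cite{HKK}, and we treat the topology as in \cite{BKKS}. With $m=\eta^2-1$ the strategy fails for two reasons: $u$ may have local maxima, which add spheres to its level sets, and the boundary integrand is not bounded below. The main new point is that $m$ can be altered for small and for large $\eta$ so as to remove both defects, while keeping $G\geq0$. This is carried out in Section \ref{small}.

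In Section \ref{local.sec} we apply Theorem \ref{key} to a Green's function, and obtain the optimal radius for the theorem of Brendle and Marques in dimension three.

\begin{theorem}\label{local}
Let $D\subset S^3$ be a smooth domain, diffeomorphic to a closed ball, which lies in an open hemisphere. There is $\epsilon>0$ such that, if $g$ is a smooth metric on $D$ with $\|g-\bar g\|_{C^1}<\epsilon$ and $(D,g)$ is a competitor for $D$ under the identity map of $\partial D$, then $g=\Phi^*\bar g$ for a diffeomorphism $\Phi$ of $D$ fixing $\partial D$ pointwise.
\end{theorem}

In particular, Theorem \ref{local} applies to caps of every radius $\delta<\pi/2$. It fails for $\delta=\pi/2$, since \cite{BMN} gives arbitrarily small smooth perturbations of the hemisphere with the same boundary metric, $R>6$ and $H>0$. Both of our proofs depend on the Gauss--Bonnet theorem, and we make no claim in higher dimensions.

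\section{Derivation of the inequality}\label{derive}

Throughout the paper we abbreviate $y:=|\nabla u|$. We write $A$ and $K$ for the second fundamental form and Gauss curvature of the level sets.

\begin{proof}[Proof of Theorem \ref{key}]
On $\{y>0\}$, consider the vector field
$$X:=\nabla y-\tfrac12m'(\eta)\nabla u=\nabla y-(\Delta u)\nu+u\,m(\eta)\nu,$$
where the second expression uses \eqref{pde}. We have the Bochner identity
$$y\Delta y=|\Hess u|^2-|\nabla y|^2+\Ric(\nabla u,\nabla u)+\langle\nabla u,\nabla\Delta u\rangle,$$
in which $|\Hess u|^2-|\nabla y|^2=y^2|A|^2+|\nabla^\Sigma y|^2$. As in \cite{Stern}, we eliminate the Ricci term by the Gauss equation $2\Ric(\nu,\nu)=R-2K+H_\Sigma^2-|A|^2$. Since $\Div\nu=H_\Sigma$, this gives
$$\Div\big(\nabla y-(\Delta u)\nu\big)=\frac{|\nabla^\Sigma y|^2}{y}+y\Big(\frac12|\mathring A|^2+\frac34H_\Sigma^2+\frac R2-K\Big)-H_\Sigma\Delta u.$$
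From $\partial_\nu y=\Delta u-yH_\Sigma$ we also get
$$\Div(um\nu)=y(m-\eta m')+m'(\Delta u-yH_\Sigma)+umH_\Sigma.$$
Add these two formulas and substitute $\Delta u=y(m/\eta+m'/2)$. The terms linear in $H_\Sigma$ sum to $-\frac32ym'H_\Sigma$, and completing the square yields
\begin{equation}\label{div}
\Div X=y(E-K),\qquad E:=Q+G+\frac{R-6}{2}.
\end{equation}

We turn to the boundary. Let $\II$ be its second fundamental form and $\Delta_\partial$ its Laplacian. We have $\Hess u(n,n)=\Delta u-\Delta_\partial f-Hz$, and $\Hess u(e,n)=\partial_ez-\II(e,\nabla f)$ for $e$ tangent to $\partial\Omega$. Hence, where $y>0$,
\begin{equation}\label{flux}
y\,\big\langle\nabla y-(\Delta u)\nu,n\big\rangle=\langle\nabla f,\nabla z\rangle-\II(\nabla f,\nabla f)-z\Delta_\partial f-Hz^2.
\end{equation}
Where $a>0$, let $\tau=\nabla f/a$, and let $\sigma$ be a unit tangent to the curve $\partial\Sigma_t$. The outward conormal of $\Sigma_t$ is $(an-z\tau)/y$, and $a\langle\nabla_\sigma\tau,\sigma\rangle=\Delta_\partial f-\partial_\tau a$. So the geodesic curvature $\kappa$ of $\partial\Sigma_t$ in $\Sigma_t$ satisfies
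\begin{equation}\label{kappa}
y\,\kappa a=a^2\II(\sigma,\sigma)-z\Delta_\partial f+z\,\partial_\tau a.
\end{equation}
Note also that $\omega=(a\,\partial_\tau z-z\,\partial_\tau a)/y$. In particular, $\kappa a$ and $\omega$ are bounded. Subtracting \eqref{kappa} from \eqref{flux}, we find that
\begin{equation}\label{bdry}
\langle X,n\rangle-\kappa a=-Hy+\omega+\frac{m(\eta)}{\eta}z.
\end{equation}
Since $\Delta_\partial f=0$ almost everywhere on $\{a=0\}$, \eqref{flux} shows that \eqref{bdry} also holds almost everywhere on $\{a=0,\,y>0\}$, if we set $\kappa a:=0$ there.

We handle critical points by the regularization of \cite{Stern}. For $\epsilon>0$, let
$$X_\epsilon:=\nabla\sqrt{y^2+\epsilon}-\tfrac12m'(\eta)\nabla u.$$
The field $m'(\eta)\nabla u$ is Lipschitz and vanishes on $\{y=0\}$. Together with the Bochner identity and Kato's inequality, this shows that almost everywhere
$$\Div X_\epsilon\geq-C\,\mathbf 1_{\{y>0\}},$$
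with $C$ independent of $\epsilon$. On $\partial\Omega$, the functions $\langle X_\epsilon,n\rangle$ converge boundedly to $\langle X,n\rangle\mathbf 1_{\{y>0\}}$.

By Sard's theorem, the critical values of $u$ and of $f$ form a compact null set $\mathcal C$. Let $U$ be an open neighborhood of $\mathcal C$. Integrate $\Div X_\epsilon$ over $\Omega$, and let $\epsilon\to0$. Using \eqref{div} outside $u^{-1}(U)$, along with the coarea formula and the Gauss--Bonnet theorem, we obtain
\begin{align*}
\int_{\Omega\setminus u^{-1}(U)}yE\leq{}&2\pi\int_{\mathbb R\setminus U}\chi(\Sigma_t)\,dt+\int_{\partial\Omega\cap\{y>0\}}\langle X,n\rangle-\int_{\partial\Omega\setminus u^{-1}(U)}\kappa a\\
&+C\,\mathrm{Vol}\big(u^{-1}(U)\cap\{y>0\}\big).
\end{align*}
Now let $U$ decrease to $\mathcal C$. By the coarea formula, the sets $u^{-1}(\mathcal C)\cap\{y>0\}$ and $f^{-1}(\mathcal C)\cap\{a>0\}$ are null in $\Omega$ and $\partial\Omega$, respectively. As $E$ is bounded below, we may pass to the limit, and \eqref{bdry} gives \eqref{main}.

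If $u$ has no critical points, then $K$ is bounded, so $\chi(\Sigma_t)$ is integrable by the Gauss--Bonnet theorem. Integrating \eqref{div} directly then gives equality.
\end{proof}

The next two lemmas will be used in the case of equality.

\begin{lemma}\label{round}
Let $u$ solve \eqref{pde} with $m=\eta^2-1$ on a connected open set where $y>0$, $Q=0$ and $R=6$. Then $y^2+u^2$ is constant, and $g$ has sectional curvature $1$.
\end{lemma}

\begin{proof}
Since $Q=0$, the level sets are umbilic with $H_\Sigma=2y/u$, and $\nabla^\Sigma y=0$. The equation then gives $\partial_\nu y=\Delta u-yH_\Sigma=-u$, so $y^2+u^2$ is a constant $c^2$. Write $u=c\sin\rho$ and $y=c\cos\rho$. Then $|\nabla\rho|=1$ and $\Hess\rho=\cot\rho\,(g-d\rho^2)$, so locally $g=d\rho^2+\sin^2\!\rho\;\gamma$ for a surface metric $\gamma$. Such a metric has $R=6+2(K_\gamma-1)/\sin^2\rho$. Hence $K_\gamma=1$, and $g$ has curvature $1$.
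\end{proof}

\begin{lemma}\label{develop}
Let $D\subset S^3$ and $(\Omega,g)$ be diffeomorphic to closed balls, and suppose that $g$ has sectional curvature $1$. Then any isometry $\iota:\partial\Omega\to\partial D$ which preserves mean curvature extends to an isometry $\Omega\to D$.
\end{lemma}

\begin{proof}
Let $\Phi:\Omega\to S^3$ be a developing map. The difference of the second fundamental forms of $\partial\Omega$ and $\partial D$ is a trace-free Codazzi tensor on a $2$--sphere. It defines a holomorphic quadratic differential, and therefore vanishes (cf.\ \cite{LT}). After composing $\Phi$ with an isometry of $S^3$, we may thus assume that $\Phi=\iota$ on $\partial\Omega$ and that $\Phi$ matches the outward normals. Extended by the identity, $\Phi$ is a local homeomorphism from the closed manifold $\Omega\cup_\iota\overline{S^3\setminus D}$ to $S^3$. It is then a covering map, and hence a homeomorphism.
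\end{proof}

\section{Scalar curvature and small convex domains}\label{small}

We begin by choosing $m$. For $\alpha>0$ and $\xi\in\mathbb R$, write $\eta=\sqrt{\alpha^2+\xi^2}$ and define
\begin{equation}\label{Tdef}
T_\alpha(\xi):=\eta\,\frac{\partial}{\partial\xi}\Big(\frac{m(\eta)}{\eta}\,\xi\Big)=m(\eta)+\Big(m'(\eta)-\frac{m(\eta)}{\eta}\Big)\frac{\xi^2}{\eta}.
\end{equation}
This function governs the dependence of the boundary integrand in \eqref{main} on the normal derivative. On any interval where $m=\eta^2-1$, we have
\begin{equation}\label{Tmodel}
T_\alpha(\xi)=2\xi^2+\alpha^2-\frac{\alpha^2}{\eta^2}.
\end{equation}

\begin{lemma}\label{profile}
There is a smooth even function $m$ such that, for $\eta\geq0$:
\begin{enumerate}
\item[(i)] $m=\eta^2-1$ on $[\frac29,\frac43]$;
\item[(ii)] $|m|+\eta|m'|\leq C\eta$;
\item[(iii)] $G\geq0$;
\item[(iv)] $|T_\alpha(\xi)-T_\alpha(\xi_0)|\leq5.4\,|\xi-\xi_0|$ for all $\xi\in\mathbb R$, whenever $h:=\sqrt{\alpha^2+\xi_0^2}$ lies in $[\frac29,\frac43]$.
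\end{enumerate}
\end{lemma}

\begin{proof}
Let $\epsilon>0$ be small. Choose a smooth concave function $\zeta:[0,\infty)\to[0,1]$ with $\zeta(0)=0$, $\zeta=1$ on $[\epsilon^2,\infty)$, and $s\zeta'(s)\leq\frac12$. This is possible because $1/s$ is not integrable at $0$. Set
$$m(\eta):=(\eta^2-1)\,\zeta(\eta^2)\qquad\text{for }0\leq\eta\leq\tfrac43.$$
Continue $m$ smoothly so that $0\leq m''\leq2$ on $[\frac43,\frac{27}{20}]$ and $m''=0$ on $[\frac{27}{20},\infty)$. Then (i) and (ii) hold. Since $s\zeta'\leq\min\{\frac12,\zeta\}$, for $\eta\leq\epsilon$ we have
\begin{equation}\label{low}
\eta^2-1\leq m\leq0,\qquad\max\{-1,2m\}\leq\eta m'\leq2\eta^2.
\end{equation}

We check (iii). For fixed $\eta$ and $m$, the expression $G$ is concave in $m'$. It equals $3-m+m^2/\eta^2$ when $m'=2m/\eta$, and $3(1+m-\eta^2)$ when $m'=2\eta$. So \eqref{low} gives $G\geq0$ on $(0,\epsilon]$. On $[\epsilon,\frac43]$ we have $G=0$. On $[\frac43,\frac{27}{20}]$, put $e=\eta-m'/2$ and $r=\eta^2-1-m$. Then $e$ is nondecreasing, $0\leq e\leq\frac1{60}$, and $0\leq r=2\int_{4/3}^\eta e\leq e/30$. Consequently,
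$$G=2e\Big(\eta+\frac1\eta\Big)-3r+\frac{2er}{\eta}-e^2\geq0.$$
Beyond $\frac{27}{20}$ we have $m=c_1\eta-c_2$ with $c_1,c_2>0$, and $G=3-c_2+\frac34c_1^2-c_1c_2/\eta$ is increasing. This proves (iii).

For (iv), we consider three ranges of $\eta=\sqrt{\alpha^2+\xi^2}$.

\emph{Case 1: $\eta\geq\frac29$.} Since $T_\alpha$ is even, it suffices to show that $0\leq T_\alpha'\leq5.4$ at all $\xi\geq0$ in this range. With $c=\xi/\eta\in[0,1]$ and $P=m'-m/\eta$, differentiating \eqref{Tdef} gives
$$T_\alpha'=m'c+2Pc(1-c^2)+\eta m''c^3.$$
Here $0\leq m''\leq2$ and $0\leq m'\leq2\eta$. Since $(\eta P)'=\eta m''$, we also have $0\leq P\leq\eta+1/\eta$. Therefore
$$0\leq T_\alpha'\leq4\eta c+\frac{2c(1-c^2)}{\eta}.$$
For $\frac29\leq\eta\leq1$, the right side is at most $4\eta+0.8/\eta\leq4.8$, because $c(1-c^2)\leq0.4$. For $1\leq\eta\leq\frac{27}{20}$, it is at most $4\eta\leq5.4$, because $2c(1-c^2)\leq4(1-c)$. For $\eta\geq\frac{27}{20}$ we have $m''=0$, $m'\leq2.7$ and $P\leq2.1$, so that $T_\alpha'\leq2.7+1.68$.

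\emph{Case 2: $\epsilon\leq\eta\leq\frac29$.} By \eqref{Tmodel},
$$T_\alpha(\xi)-T_\alpha(\xi_0)=(\xi-\xi_0)(\xi+\xi_0)\Big(2+\frac{\alpha^2}{\eta^2h^2}\Big).$$
We have $\alpha\leq\eta$, and $\alpha|\xi+\xi_0|\leq\eta h$ by the Cauchy--Schwarz inequality. The difference quotient is thus bounded in absolute value by
$$2(\eta+h)+\frac1h\leq\frac49+2h+\frac1h\leq\frac89+\frac92<5.4.$$

\emph{Case 3: $\eta\leq\epsilon$.} By \eqref{Tdef}, $T_\alpha(\xi)$ is a convex combination of $m$ and $\eta m'$, so \eqref{low} gives $-1\leq T_\alpha(\xi)\leq2\epsilon^2$. Since $\alpha,|\xi|\leq\epsilon$, we also have $T_\alpha(\xi_0)=2h^2+O(\epsilon^2)$ and $|\xi-\xi_0|\geq h-2\epsilon$. The difference quotient is bounded in absolute value by $2h+1/h+O(\epsilon)$. As $2h+1/h<5$, this is less than $5.4$ once $\epsilon$ is small.
\end{proof}

We fix this $m$ for the rest of the section.

\begin{proof}[Proof of Theorem \ref{global}]
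\emph{Step 1: the model solution.} The interval of $d\in(0,\pi/2)$ on which $\frac29<\cot d<\frac43$ has length $\arctan\frac67$, which exceeds $2\pi/9$. We can therefore choose $p\in S^3\setminus D$ so that the distance $d$ from $p$ satisfies
\begin{equation}\label{window}
\tfrac29<\cot d<\tfrac43\qquad\text{on }D.
\end{equation}
The function $u_0:=\sin d$ has $\eta=\cot d$. By Lemma \ref{profile}(i), it solves \eqref{pde} on $D$, with $Q=G=0$ and no critical points. Let $f=u_0|_{\partial D}$, $a=|\nabla f|$ and $z_0=\partial_nu_0$.

At a critical point of $d|_{\partial D}$, its Hessian is $(\cot d)\bar g\pm\II$. This form is definite, since the principal curvatures exceed $\frac43$. Thus $f$ is a Morse function on a $2$--sphere with no saddle points. It has exactly two critical points, and each of its regular level sets is a single circle. In particular, the level sets of $u_0$ in $D$ are discs.

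For $x\in\partial D$ with $a(x)>0$ and for $z\in\mathbb R$, define
$$B(x,z):=H_0\sqrt{a^2+z^2}+(\Delta_\partial f)\arcsinh\frac za-\frac{m(\eta)}{\eta}z,\qquad\eta=\frac{\sqrt{a^2+z^2}}{f}.$$
For any smooth function $z$ on $\partial D$, we have $|\arcsinh(z/a)|\leq\log(C/a)$. We may therefore integrate by parts across the two zeros of $a$, and obtain
\begin{equation}\label{parts}
\int_{\partial D}\Big(H_0\sqrt{a^2+z^2}-\omega-\frac{m(\eta)}{\eta}z\Big)=\int_{\partial D}B(x,z).
\end{equation}
The equality case of Theorem \ref{key}, applied to $u_0$, now reads
\begin{equation}\label{model}
\int_{\partial D}B(x,z_0)=2\pi(\max f-\min f).
\end{equation}

\emph{Step 2: the boundary inequality.} We claim that
\begin{equation}\label{Bmin}
B(x,z)>B(x,z_0(x))\qquad\text{for all }z\neq z_0(x).
\end{equation}
Put $\alpha=a/f$, $\xi=z/f$ and $\xi_0=z_0/f$, so that $h=\sqrt{\alpha^2+\xi_0^2}=\cot d$. We have
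$$\Hess u_0=u_0\big(h^2(\bar g-\nu\otimes\nu)-\nu\otimes\nu\big),$$
and the component of $\nu$ tangent to $\partial D$ has length $\alpha/h$. Taking the trace over $T\partial D$ and using \eqref{Tmodel}, we get
$$\Delta_\partial f+H_0z_0=f\Big(2h^2-\alpha^2-\frac{\alpha^2}{h^2}\Big)=f\,T_\alpha(\xi_0).$$
It follows from \eqref{Tdef} that
\begin{align*}
\sqrt{a^2+z^2}\;\partial_zB&=H_0z+\Delta_\partial f-fT_\alpha(\xi)\\
&=f\Big(H_0(\xi-\xi_0)-\big(T_\alpha(\xi)-T_\alpha(\xi_0)\big)\Big).
\end{align*}
Since $H_0\geq2\cot(\pi/9)>5.49$, Lemma \ref{profile}(iv) shows that $\partial_zB$ has the sign of $z-z_0$. This proves \eqref{Bmin}.

\emph{Step 3: the solution on a competitor.} Let $(\Omega,g)$ be a competitor for $D$. As $H>0$, we can extend $\Omega$ to a complete manifold by attaching an end which is foliated by strictly mean convex spheres and is Euclidean outside a compact set. By the maximum principle, all closed minimal surfaces lie in the interior of $\Omega$.

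We now use \cite[Lemma 4.1]{HI}, which needs no curvature assumption. It states that the metric completion of the region outside all closed minimal surfaces is diffeomorphic to $\mathbb R^3$ minus finitely many open balls with disjoint closures, and that its boundary is minimal and minimizes area in its homology class. Removing the attached end, we obtain a compact, simply connected manifold $\Omega'$ with $\partial\Omega'=\partial\Omega\sqcup S$, where $S$ is a finite union of minimal spheres. If $S$ is empty, then $\Omega'=\Omega$ is a ball.

We solve \eqref{pde} on $\Omega'$ with
$$u=f\ \text{ on }\partial\Omega,\qquad\partial_nu=0\ \text{ on }S.$$
To do so, multiply the right side of \eqref{pde} by $s\in[0,1]$, and in it replace the undifferentiated $u$ by its truncation to $[\min f,\max f]$. By Lemma \ref{profile}(ii), every solution satisfies $|\Delta u|\leq C|\nabla u|$, and hence a linear equation $\Delta u=\langle Y,\nabla u\rangle$ with $Y$ bounded. The strong maximum principle and the Hopf lemma give
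\begin{equation}\label{range}
\min f\leq u\leq\max f,
\end{equation}
so the truncation has no effect. Elliptic estimates and interpolation then bound $u$ in $W^{2,q}$ for every $q<\infty$, uniformly in $s$. The Leray--Schauder theorem gives a solution for $s=1$. It is smooth, because $m$ is even and so the right side of \eqref{pde} is a smooth function of $(u,\nabla u)$.

Let $t$ be a regular value of $u$ and of $u|_{\partial\Omega'}$, and suppose that some component of $\Sigma_t$ misses $\partial\Omega$. Since $\Omega'$ is simply connected, this component cuts off a region disjoint from $\partial\Omega$. On the boundary of that region, either $u=t$ or $\partial_nu=0$. The maximum principle forces $u\equiv t$ there, which is impossible. As $\Sigma_t\cap\partial\Omega$ is a single circle, $\Sigma_t$ is therefore connected and has nonempty boundary. Hence $\chi(\Sigma_t)\leq1$.

\emph{Step 4: conclusion.} Apply Theorem \ref{key} to $u$. The boundary integrand vanishes on $S$, where both the mean curvature and $z$ are zero. Using \eqref{parts} and \eqref{range}, and subtracting \eqref{model}, we arrive at
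\begin{equation}\label{mass}
\int_{\partial\Omega}(H_0-H)|\nabla u|\geq\int_{\Omega'}|\nabla u|\Big(Q+G+\frac{R-6}{2}\Big)+\int_{\partial\Omega}\big(B(x,z)-B(x,z_0)\big).
\end{equation}
The left side is nonpositive, while each term on the right is nonnegative by Lemma \ref{profile}(iii) and \eqref{Bmin}. We conclude that $z=z_0$ and $H=H_0$ on $\partial\Omega$, and that $Q=0$ and $R=6$ wherever $y>0$.

Along $\partial\Omega$ we now have $y^2+u^2=1$ and $\eta=\cot d$. Let $W$ be the component of the open set $\{\frac29<\eta<\frac43\}$ which contains $\partial\Omega$. By Lemma \ref{round}, $g$ has curvature $1$ on $W$, and $\eta=\sqrt{1-u^2}/u$ there. By \eqref{window} and \eqref{range}, $\eta|_W$ takes values in a compact subset of $(\frac29,\frac43)$. So $W$ is also closed, and $W=\Omega'$.

Thus $\Ric=2g$ on $\Omega'$. If $S$ were nonempty, moving it into $\Omega'$ at unit speed would decrease its area, by the second variation formula. This contradicts its minimizing property. Hence $\Omega=\Omega'$ is a ball of curvature $1$ with $H=H_0$, and Lemma \ref{develop} completes the proof.
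\end{proof}

\begin{remark}
The derivation of \eqref{mass} used only $H>0$, and not $H\geq H_0$. It therefore gives the positivity of a weighted Brown--York mass, with the sphere as reference space, for every mean convex filling of $\partial D$ with $R\geq6$. The weight $|\nabla u|$ depends on the filling. On $D$ itself it is the static potential $\cos d$.
\end{remark}

\begin{proof}[Proof of Corollary \ref{closed}]
Let $D$ be the concentric closed ball of radius $\pi/9$. Removing the copy of $S^3\setminus D$ from $M$ leaves a competitor for $D$. By Theorem \ref{global}, $M$ is simply connected and has curvature $1$.
\end{proof}

\section{Rigidity up to the hemisphere}\label{local.sec}

In this section we take $m=\eta^2-1$ for all $\eta$. We extend the competitor by the round metric, and look for a Green's function whose outermost level set satisfies $\eta=H_\Sigma/2$. On such a surface the boundary term in \eqref{main} is a multiple of the Willmore energy, which has a sharp lower bound in $S^3$. This parallels the role of the Hawking mass in \cite{HI}.

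\begin{proof}[Proof of Theorem \ref{local}]
Choose $o\in S^3\setminus\partial D$ and $r<\pi/2$ so that $D$ lies in the open ball of radius $r$ about $o$. Let $d$ be the round distance from $o$. Let $\hat g$ be the metric equal to $g$ on $D$ and to $\bar g$ elsewhere. Fix $\gamma\in(0,1)$, and for a small function $\varphi\in C^{2,\gamma}(S^2)$ of mean zero, put $\Omega_\varphi=\{d\leq r+\varphi\}$ in polar coordinates about $o$. For $b>0$, let $w$ be the weak solution of
$$-\Delta_{\hat g}w+w=4\pi\delta_o\ \text{ in }\Omega_\varphi,\qquad w=b\ \text{ on }\partial\Omega_\varphi.$$
It is positive, and away from $o$ it is smooth up to $\partial D$ from each side. Since $g$ and $\bar g$ induce the same metric on $\partial D$, both $w$ and its unit normal derivative match across $\partial D$. Define
$$\mathcal F(g,\varphi,b):=\Big(\partial_n\log w+\frac12H_{\partial\Omega_\varphi}\Big)\Big|_{\partial\Omega_\varphi}\in C^{\gamma}(S^2).$$
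At $(\bar g,0,1/\sin r)$ we have $w=1/\sin d$, and so $\mathcal F=0$.

\emph{Step 1: solving $\mathcal F=0$.} Pull $\Omega_\varphi$ back to $\Omega_0$ by a radial diffeomorphism which is affine in $\varphi$ and is the identity near $D\cup\{o\}$. Linear elliptic theory then shows that $\mathcal F$ is $C^1$ in $(\varphi,b)$. Moreover, $\mathcal F$ and this derivative depend continuously on $g$ in the $C^1$ topology.

Let $\Lambda$ be the Dirichlet--to--Neumann operator of $-\Delta+1$ on the round ball $\Omega_0$. It acts on the spherical harmonics of each degree by a positive constant. Under a variation $(\dot\varphi,\dot b)$ at $(\bar g,0,1/\sin r)$, the variation of $w$ is the regular solution of $\Delta v=v$ with boundary values $\dot b+\dot\varphi\cot r/\sin r$. The variation of the mean curvature is $-(\Delta_{S^2}+2)\dot\varphi/\sin^2r$. Since $(1/\sin r)''=(1+2\cot^2r)/\sin r$, the linearization of $\mathcal F$ is
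$$(\dot\varphi,\dot b)\longmapsto-\frac{(\Delta_{S^2}+2)\dot\varphi}{2\sin^2r}+\cot r\,\Lambda\dot\varphi+(1+2\cot^2r)\dot\varphi+\sin r\,(\Lambda+\cot r)\dot b.$$
Because $\cot r>0$, this map multiplies $\dot b$, and each spherical harmonic $\dot\varphi$ of degree $\ell\geq1$, by a positive constant. It is therefore injective. It is also a compact perturbation of the isomorphism $(\dot\varphi,\dot b)\mapsto\dot b-\Delta_{S^2}\dot\varphi/(2\sin^2r)$, so it is invertible.

By the implicit function theorem, for $g$ close to $\bar g$ in $C^1$ there is a solution $(\varphi,b)$ of $\mathcal F=0$, which tends to $(0,1/\sin r)$ as $g\to\bar g$. Elliptic regularity for the equation $\mathcal F=0$ shows that $\varphi$ is smooth.

\emph{Step 2: the level sets.} As $g\to\bar g$ in $C^1$, Schauder estimates for the transmission problem show that $w\to1/\sin d$ in $C^1$ on each side of $\partial D$, away from $o$. The coefficients are uniformly Lipschitz near $o$. So in coordinates $x$ centered at $o$, we have the uniform estimate
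$$\nabla w=\nabla\big(|x|_{\hat g(o)}^{-1}\big)+O(|x|^{-3/2}).$$
Since $r<\pi/2$, it follows that the radial derivative of $w$ is negative throughout $\Omega_\varphi\setminus\{o\}$, once $\|g-\bar g\|_{C^1}$ is small. Thus $u:=1/w$ solves \eqref{pde} on each side of $\partial D$ and has no critical points. Its level sets $\Sigma_t$, for $0<t\leq t_1:=1/b$, are radial graphs, and hence topological spheres.

\emph{Step 3: conclusion.} For small $s>0$, apply the equality case of Theorem \ref{key} to the two pieces into which $\partial D$ cuts $\{s\leq u\leq t_1\}$, and add the results. For almost every $t$, the two parts of $\Sigma_t$ meet along circles, so their Euler characteristics sum to $2$. There are three kinds of boundary terms.

Along $\partial D$, the two pieces have the same $f$ and opposite values of $z$, and their mean curvatures are $H$ and $-H_0$. The terms odd in $z$ cancel, leaving $(H-H_0)y$.

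Along $\Sigma_s$, the usual expansion of the Green's function gives $y=O(1)$, $H_\Sigma=O(1/s)$ and $\mathrm{Area}(\Sigma_s)=O(s^2)$. This boundary term is therefore $O(s)$.

Along $\Sigma_{t_1}=\partial\Omega_\varphi$, we have $\omega=0$ and $z=y$, and the equation $\mathcal F=0$ says that $\eta=H_\Sigma/2$. The integrand is
$$H_\Sigma y-t_1(\eta^2-1)=t_1\Big(1+\frac14H_\Sigma^2\Big)=t_1\Big(K+\frac12|\mathring A|^2\Big),$$
where the last equality is the Gauss equation in the round sphere. By the Gauss--Bonnet theorem, its integral is at least $4\pi t_1$.

Letting $s\to0$, we obtain
$$4\pi t_1\geq\int_{\Omega_\varphi}y\Big(Q+\frac{R-6}{2}\Big)+\int_{\partial D}(H-H_0)y+4\pi t_1.$$
Hence $H=H_0$ on $\partial D$, while $Q=0$ and $R=6$ on $D\setminus\{o\}$. By Lemma \ref{round}, $g$ has curvature $1$. Lemma \ref{develop}, applied to the identity map of $\partial D$, gives the diffeomorphism $\Phi$.
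\end{proof}

\end{document}
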